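# A first-order polaron–molecule transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an impurity of finite mass in an ideal Fermi gas in two or three dimensions, in the thermodynamic limit. The interaction is the zero-range two-channel interaction that describes a Feshbach resonance. For a narrow resonance and every mass ratio, we prove that there is exactly one detuning at which the ground state changes from a polaron to a dressed molecule. At this point both are ground states, the energy has a kink, and the quasi-particle weight drops from nearly one to zero. For resonances of arbitrary width we prove that both phases occur.

## 1 Introduction

This paper concerns one impurity of mass $M>0$ in an ideal Fermi gas in $\mathbb R^d$, $d\in\{2,3\}$. The impurity can absorb a fermion at its own position and turn into a molecule of mass $M+1$. In units where the Fermi energy is $1$, the formal Hamiltonian is
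$$
\frac{p^2}{M+n}+\int k^2a_k^*a_k\,dk+(1+\nu)n+g\big(\psi^*(y)\sigma+\sigma^*\psi(y)\big),\qquad \psi(y)=\int e^{iky}a_k\,dk. \tag{1}
$$
Here $y$ and $p$ are the position and momentum of the impurity. The operator $\sigma$ annihilates one additional fermionic mode, whose occupation $n=\sigma^*\sigma$ records whether the molecule has formed. The constant $g>0$ measures the width of the resonance, and $\nu\in\mathbb R$ is the detuning from the Fermi energy. This is the standard two-channel model of the Fermi polaron [1, 2, 3]. The pure point interaction studied by Griesemer and Linden [4, 5] arises formally as $g\to\infty$ with $\nu/g^2$ fixed.

The main question about this system is the form of its ground state. One expects a dressed impurity, the *polaron*, for weak attraction, a dressed *molecule* for strong attraction, and a first-order transition between them. We prove this for small $g$.

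We work at infinite volume with particles and holes. Let $b_k=a_k$ for $|k|>1$ and $b_k=a_{-k}^*$ for $|k|<1$. The Hilbert space is $L^2(\mathbb R^d_y)\otimes\mathcal F$, where $\mathcal F$ is the antisymmetric Fock space on which $\sigma$ and the $b_k$ act. Put
$$
\omega(k)=|k^2-1|,\qquad H_f=\int\omega\,b_k^*b_k\,dk,\qquad P_f=\int k\,b_k^*b_k\,dk,\qquad H_0=\frac{p^2}{M+n}+H_f .
$$
With an ultraviolet cutoff $u>2$ the Hamiltonian is
$$
H_0+\nu_un+\int_{|k|\le u}(b_k^*T_k+T_k^*b_k)\,dk,\qquad \nu_u=\nu+g^2\int_{2<|k|\le u}\frac{dk}{(1+\frac1M)k^2}, \tag{2}
$$
where $T_k=ge^{-iky}\sigma$ for $|k|>1$ and $T_k=-ge^{-iky}\sigma^*$ for $|k|<1$. As $u\to\infty$ it converges in the norm resolvent sense to a semibounded operator $H$. The number $E(\nu):=\inf\operatorname{spec}H$ is the thermodynamic limit of the energy that the impurity adds to the gas. Both facts are proved in the appendix.

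The operator $H$ conserves the momentum $p+P_f$ and the charge
$$
Q=n+\#\{\text{particles}\}-\#\{\text{holes}\}.
$$
We write $H(P)$ for its fibre on $\mathcal F$ at momentum $P$, and $H_Q(P)$ for the restriction to charge $Q$. The bare impurity is the vacuum $\Omega_0$, and the bare molecule is $\Omega_1=\sigma^*\Omega_0$. The quasi-particle weight is
$$
Z(\nu):=\big\|\mathbf 1\big(H(0)=E(\nu)\big)\Omega_0\big\|^2 .
$$

The transition was predicted by Prokof'ev and Svistunov [6]. It has been studied by variational and diagrammatic methods in three dimensions [7, 8], in two dimensions [9], and at narrow resonances [1, 2, 3]. Its sharpness has been disputed [10], and an experiment at finite temperature and impurity density saw a smooth change [11]. The mathematical literature treats stability [4, 12, 13], variational principles [5], and bounds and asymptotics for the energy [14, 15]. These works do not decide whether a transition occurs.

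For $g=0$ two levels cross at $\nu=0$. The difficulty is that they are coupled through gapless excitations. For $M=\infty$ this coupling removes the transition for every $g>0$. That recoil should restore it is understood heuristically [8, 16, 17]. We prove that the operators $T_k$ are weak between states of low energy, by an induction on the energy scale. An artificial mass combined with the pull-through formula, the overlap argument for uniqueness, and the control of a mass shell scale by scale are ideas due to Fröhlich [18], Bach, Fröhlich and Sigal [19], and Pizzo [20], respectively. The new step is Lemma 8, in which the bound on $T_k$ improves itself.

## 2 A first-order transition for the Fermi polaron in $\mathbb R^2$ and $\mathbb R^3$

**Theorem 1.** *Let $d\in\{2,3\}$ and $M>0$. There are $g_0,C>0$ such that for every $g\in(0,g_0]$ there is a number $\nu_c\in[-Cg,Cg]$ with the following properties.*

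*(a) $E(\nu)$ is an eigenvalue of $H(P)$ if and only if $P=0$. The eigenspace is spanned by a vector $\Psi_0$ if $\nu>\nu_c$, by a vector $\Psi_1$ if $\nu<\nu_c$, and by both if $\nu=\nu_c$. The normalised vector $\Psi_Q$ has charge $Q$, and $\|\Psi_Q-\Omega_Q\|\le Cg$.*

*(b) $Z(\nu)\ge1-Cg^2$ for $\nu\ge\nu_c$, and $Z(\nu)=0$ for $\nu<\nu_c$.*

*(c) $E$ is concave, and continuously differentiable on $\mathbb R\setminus\{\nu_c\}$, with*
$$
1-Cg^2\le E'(\nu)\le1\quad(\nu<\nu_c),\qquad 0\le E'(\nu)\le Cg^2\quad(\nu>\nu_c).
$$
*In particular, $E$ is not differentiable at $\nu_c$.*

**Remarks.**

(i) For a general Fermi momentum $k_F$ the hypothesis reads $g^2\le g_0^2k_F^{4-d}$. The theorem therefore applies to any given resonance at sufficiently high density.

(ii) The number $E(\nu)$ is the bottom of the spectrum of *every* $H_Q(P)$. Indeed, the coupling to the modes with $\omega<\lambda$ has norm $O(\sqrt\lambda)$, and these modes can carry any momentum and charge at arbitrarily small cost. So there is no gap, and the transition is not a crossing of the lowest energies of two symmetry sectors.

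(iii) In both ground states the expected number of excitations near the Fermi surface is finite; see (17). There is no orthogonality catastrophe, even at $\nu_c$.

Both phases exist without any restriction on $g$.

**Theorem 2.** *Let $d\in\{2,3\}$, $M>0$ and $g>0$. If $|\nu|$ is large enough, then $E(\nu)$ is an eigenvalue of $H(P)$ only for $P=0$, and it is simple. The eigenvector has charge $0$ for $\nu>0$ and charge $1$ for $\nu<0$. Moreover, $Z(\nu)\to1$ as $\nu\to+\infty$, while $Z(\nu)=0$ for all sufficiently negative $\nu$.*

The kink is visible in large finite systems. Consider (1), renormalised as in (2), in a periodic box of side $\ell$. Let the number of fermions, free or bound, be $\#\{k\in(2\pi/\ell)\mathbb Z^d:|k|\le1\}$. Let $E_\ell(\nu)$ be the ground state energy minus that of the ideal gas, and let $n_\ell(\nu)$ be the expectation of $n$ in any ground state.

**Corollary 3.** *Under the assumptions of Theorem 1, $E_\ell(\nu)\to E(\nu)$ as $\ell\to\infty$, and $n_\ell(\nu)\to E'(\nu)$ for $\nu\ne\nu_c$. Thus the limiting molecule fraction jumps at $\nu_c$ by at least $1-2Cg^2$.*

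## 3 Proofs

Most of this section serves to prove the infrared bound (5) below. Constants $C,c>0$ depend only on $d$ and $M$. The cutoff $u$ is finite until Proposition 9, and all estimates are uniform in it.

We treat a class of Hamiltonians simultaneously. A *model* consists of a rotation invariant set of modes $Y\supset\{\omega\ge\frac12\}$ and a radial dispersion $\varpi$ on $Y$. We require $\varpi=\omega$ on $\{\omega\ge\frac12\}$ and $\omega\le\varpi\le\frac12$ on the rest of $Y$. Its Hamiltonian, again called $H$, is (2) with the modes restricted to $Y$ and $\omega$ replaced by $\varpi$. For $\lambda\le\frac12$, removing the modes with $\varpi<\lambda$, or raising $\varpi$ to $\max\{\varpi,\lambda\}$, produces another model. In every model $|\{\varpi\le t\}|\le Ct$ for $t\le\frac12$. We set
$$
E=\inf\operatorname{spec}H,\qquad L=H-E,\qquad \Pi_t=\mathbf 1(L\le t),\qquad \|\Psi\|_t=\|(1+L/t)^{1/2}\Psi\|.
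$$
The number of excitations with $a\le\varpi\le b$ is denoted by $N[a,b]$.

We call the parameters $(g,\nu,u)$ *$\eta$-free* if there is a number $\nu_*$ with the following property. Put $E_*=\min\{0,\nu_*\}$. Every model satisfies $H\ge E_*-\frac12$, and the resolvents $R=(H-E_*+1)^{-1}$ and $R_*=(H_0+\nu_*n-E_*+1)^{-1}$ satisfy
$$
\|R-R_*\|\le\eta,\qquad \min\big\{\|g\sigma R^{1/2}\|,\ \|g\sigma^*R^{1/2}\|\big\}\le\eta. \tag{3}
$$
For small $\eta$ this implies $|E-E_*|\le C\eta$. The next lemma is proved in the appendix.

**Lemma 4.** *The following statements hold uniformly in $u\in(2,\infty]$.*

*(a) If $g$ is small, the parameters are $Cg$-free for all $\nu$. Here $\nu_*=\nu$ for $\nu\ge-1$, and $\nu_*\le-1$ otherwise.*

*(b) Given $g$ and $\eta$, the parameters are $\eta$-free for large $|\nu|$, and $\nu_*\to\pm\infty$ as $\nu\to\pm\infty$.*

Let $\mathcal T$ be the set of the operators $\pm ge^{-iky}\sigma$ and $\pm ge^{-iky}\sigma^*$ with $\omega(k)\le\frac12$. It is closed under taking adjoints. By (3), every $T\in\mathcal T$ obeys
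$$
|\langle\Psi',T\Psi\rangle|\le C\eta\big(\|\Psi'\|\,\|\Psi\|_1+\|\Psi'\|_1\|\Psi\|\big). \tag{4}
$$
For a bounded set $X$ of modes, let $V(X)=\int_X(b_k^*T_k+T_k^*b_k)\,dk$. Fermionic field operators are bounded, so $V(X)$ obeys (4) with an additional factor $|X|^{1/2}$.

Fix $\kappa=\frac1{80}$, $\delta=\frac1{100}$, $s=\frac12+\delta$ and $w(x)=\min\{x^s,x^{1/2}\}$. **In Lemmas 5–8 we assume that the parameters are $\eta$-free with $\eta$ small, and that for some $\varepsilon>0$**
$$
\|\Pi_tT\Pi_t\|\le\eta\,t^{1/2+\kappa}\quad\text{for all models, all }T\in\mathcal T\text{ and all }t\in[\varepsilon,\tfrac12]. \tag{5}
$$

Given $\lambda\le\frac12$, we call the modes with $\varpi<\lambda$ *soft*. Let $H_s$ be their kinetic energy and $V$ their coupling. Removing them leaves the *hard* model, with ground state energy $E_h$ and shifted Hamiltonian $L_h\ge0$. Then
$$
H-E_h=K+V,\qquad K:=L_h+H_s .
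$$
We also put $S=(1+H_s/\lambda)^{1/2}$ and $w_h=w(L_h+\lambda)$. The operator $L_h$ is even in the fields, so it commutes with the soft $b_k$. If $X$ is soft, the bound (4) for $V(X)$ holds with $\|\cdot\|_1$ defined by $L_h$. We say that $X$ has *density* $\rho$ if $|X\cap\{\varpi\le t\}|\le\rho t$ for all $t>0$.

**Lemma 5.** *Let $\varepsilon\le\lambda\le\frac12$, let $T\in\mathcal T$, and let $X$ be a soft set of density $\rho$. Then*
$$
|\langle\Psi',T\Psi\rangle|\le C\eta\big(\|w(L+\lambda)\Psi'\|\,\|\Psi\|+\|\Psi'\|\,\|w(L+\lambda)\Psi\|\big), \tag{6}
$$
*and the same holds with $w_h$ in place of $w(L+\lambda)$. Moreover,*
$$
|\langle\Psi',V(X)\Psi\rangle|\le C\eta\sqrt{\rho\lambda}\,\big(\|w_h\Psi'\|\,\|S\Psi\|+\|\Psi'\|\,\|w_hS\Psi\|\big), \tag{7}
$$
$$
|E-E_h|\le C\eta\lambda,\qquad \tfrac12(K+\lambda)\le L+\lambda\le2(K+\lambda). \tag{8}
$$

*Proof.* Let $t_i=2^i\lambda$ for $0\le i\le I$, where $t_I\in(\frac14,\frac12]$. Put $\Delta_i=\Pi_{t_i}-\Pi_{t_{i-1}}$, with $\Pi_{t_{-1}}=0$. Then
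$$
\Pi_{t_I}T\Pi_{t_I}=\sum_i\big(\Delta_iT\Pi_{t_i}+\Pi_{t_{i-1}}T\Delta_i\big).
$$
We use (5) for each term, together with $\|\Delta_i\Psi\|\le Ct_i^{-s}\|w(L+\lambda)\Psi\|$. The sum $\sum_i t_i^{\kappa-\delta}$ is bounded because $\kappa>\delta$. The terms containing $1-\Pi_{t_I}$ are bounded by (4), since $w(L+\lambda)\ge c(L+1)^{1/2}$ on the range of this projection. This proves (6). The same argument with the spectral projections of $L_h$ gives the version with $w_h$.

For (7), let $t\in[\lambda,\frac12]$ and $\pi=\mathbf 1(L_h\le t)$. We claim that
$$
\|\pi V(X)\pi\Psi\|\le C\eta\sqrt{\rho\lambda}\;t^{1/2+\kappa}\sqrt{\log(1/t)}\;\|S\Psi\|. \tag{9}
$$
By (4), the modes with $\varpi<t^2\lambda$ contribute at most $C\eta\sqrt{\rho\lambda}\,t\|\Psi\|$. Let $X'$ be the rest of $X$. A dyadic decomposition gives $\int_{X'}dk/\varpi\le C\rho\log(1/t)$, so
$$
\int_{X'}\|b_k\Psi\|\,dk\le C\sqrt{\rho\log(1/t)}\,\|H_s^{1/2}\Psi\|.
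$$
By (5), the operators $A_k=\pi T_k\pi$ have norm at most $\alpha:=\eta t^{1/2+\kappa}$. This bounds the annihilation part $\int_{X'}A_k^*b_k\Psi\,dk$. For the creation part, the anticommutation relations give
$$
\Big\|\int_{X'}b_k^*A_k\Psi\,dk\Big\|^2\le\alpha^2\rho\lambda\|\Psi\|^2+\alpha^2\Big(\int_{X'}\|b_k\Psi\|\,dk\Big)^2 .
$$
This proves (9), and (7) follows by the dyadic summation used for (6).

If $\Psi'=\Psi$, the two terms in each dyadic step are complex conjugates of expressions of the first type. So we may always place $S$ on the factor that does not carry $w_h$. This yields
$$
|\langle\Psi,V\Psi\rangle|\le C\eta\sqrt\lambda\,\|w_h\Psi\|\,\|S\Psi\|\le C\eta\langle\Psi,(K+\lambda)\Psi\rangle .
$$
Since $\inf\operatorname{spec}K=0$, this implies (8) for small $\eta$. ∎

For $\lambda\le t\le\frac12$, (8) shows that replacing $L$ by $K$ changes $\|\cdot\|_t$ by a bounded factor. Since $w(x)\le x^{1/2}$, we also obtain
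$$
|\langle\Psi',T\Psi\rangle|\le C\eta\sqrt t\,\|\Psi'\|_t\|\Psi\|_t,\qquad
|\langle\Psi',V(X)\Psi\rangle|\le C\sqrt{\rho\lambda t}\,\|\Psi'\|_t\|S\Psi\|_t . \tag{10}
$$

**Lemma 6.** *Let $\varepsilon\le t\le\frac14$ and let $\Phi\in\operatorname{Ran}\Pi_t$ be normalised.*

*(a) For $\Lambda\le\frac12$ we have $\langle\Phi,N[2t,\Lambda]\Phi\rangle\le C\eta^2\Lambda^{2\delta}$. The probability that $\Phi$ contains any excitation with $\varpi\ge2t$ is at most $C\eta^2$. Both bounds also hold in every fibre, for normalised $\Phi\in\operatorname{Ran}\mathbf 1(H(P)<E+t)$.*

*(b) If $2t\le\lambda\le\frac12$, then $\|S\Phi\|_\lambda\le C$.*

*Proof.* (a) We use the pull-through formula
$$
b_kL=(L+\varpi(k))b_k+T_k. \tag{11}
$$
For almost every $k$ with $2t\le\varpi(k)\le\frac12$, integrating it gives
$$
b_k\Phi=-\int_0^\infty e^{-\tau(L+\varpi(k))}T_ke^{\tau L}\Phi\,d\tau .
$$
By (6), $\|e^{-\tau L}T_k\Pi_t\|\le C\eta(\tau^{-s}+t^s)$. Therefore $\|b_k\Phi\|\le C\eta\,\varpi(k)^{s-1}$. The first claim follows from $\int_{\varpi\le\Lambda}\varpi^{2\delta-1}dk\le C\Lambda^{2\delta}$.

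On the subspace containing an excitation with $\varpi>\frac12$ we have $R_*\le\frac23$. On $\operatorname{Ran}\Pi_t$ we have $R\ge\frac45-C\eta$. By (3), the product of the two projections has norm at most $C\eta$. This gives the second claim.

For the fibres, replace $\Pi_t$ by $f(L)$, where $f$ is continuous, $0\le f\le1$, and $f=0$ on $[t,\infty)$. The bounds then hold for almost every $P$. They extend to every $P$ by norm continuity of $P\mapsto f(H(P)-E)$ and lower semicontinuity. Finally let $f$ increase to $\mathbf 1_{(-\infty,t)}$.

(b) For soft $k$, (11) and (10) give
$$
\|b_k\Phi\|_\lambda\le\lambda^{-1}\|b_kL\Phi\|+\|b_k\Phi\|+C\lambda^{-1/2}.
$$
Since $H_s\le2(L+\lambda)$, it follows that $\int_{\rm soft}\varpi\|b_k\Phi\|_\lambda^2\,dk\le C\lambda$. Now use (8) and
$$
\langle\Phi,(K+\lambda)H_s\Phi\rangle=\int_{\rm soft}\varpi\,\langle b_k\Phi,(K+\varpi+\lambda)b_k\Phi\rangle\,dk\le C\lambda^2 .\qquad∎
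$$

The next lemma shows that a model with a gap has a low-energy band of non-vanishing curvature, uniformly in the gap.

**Lemma 7.** *Let $2\varepsilon\le\Lambda\le\frac12$ and suppose that $\varpi\ge\Lambda$ on $Y$. Then the spectral subspace of $H_Q(P)$ below $E+\Lambda/2$ has dimension at most one, and it is trivial unless $Q\in\{0,1\}$. Moreover, $E=\inf\operatorname{spec}H(0)$ and*
$$
H(P)\ge E+c\min\{\Lambda,P^2\}. \tag{12}
$$

*Proof.* By Lemma 6(a), every unit vector in the spectral subspace lies within $C\eta<1$ of the states without excitations. In the sector $Q$ these are the multiples of $\Omega_Q$ if $Q\in\{0,1\}$, and there are none otherwise. This proves the first claim.

Let $\Lambda_j=2^{J-j}\Lambda$ for $0\le j\le J$, where $\Lambda_0\in(\frac14,\frac12]$. Let $H^j$ be the model with dispersion $\max\{\varpi,\Lambda_j\}$, and let $E_j$ be its ground state energy. Thus $H^J=H$. Fix $Q\in\{0,1\}$ and a unit vector $\mathbf e$, and put
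$$
e_j(x)=\inf\operatorname{spec}H^j_Q(x\mathbf e).
$$
By rotation invariance, $e_j$ is even and independent of $\mathbf e$. Let $\eta_j=C\eta\Lambda_j^{2\delta}$. We need two facts.

(A) *If $e_{j+1}(x)<E_{j+1}+\Lambda_{j+1}/2$, then $0\le e_j(x)-e_{j+1}(x)\le\eta_j\Lambda_j$. Consequently $0\le E_j-E_{j+1}\le\eta_j\Lambda_j$.*

Indeed, $0\le H^j-H^{j+1}\le\Lambda_jN[\Lambda_{j+1},\Lambda_j]$. Use the eigenvector of $H^{j+1}$ as a trial state and apply Lemma 6(a).

(B) *If $e_j(x)\le E_j+\Lambda_j/4$, then $e_j\le E_j+\frac38\Lambda_j$ and $|e_j'''|\le C\Lambda_j^{-1/2}$ within distance $c\sqrt{\Lambda_j}$ of $x$.*

To see this, write
$$
H^j(P+\tau\mathbf e)=H^j(P)+\tau v+\frac{\tau^2}{M+n},\qquad v=\frac{2\,\mathbf e\cdot(P-P_f)}{M+n}.
$$
For real $\tau$ this operator is at least $E_j$. Taking $\tau=\pm\sqrt{\Lambda_j}$ gives
$$
\pm v\le C\Lambda_j^{-1/2}\big(H^j(P)-E_j+\Lambda_j\big).
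$$
The simple eigenvalue $e_j(x)$ has distance at least $\Lambda_j/4$ from the remaining spectrum in its sector. By analytic perturbation theory for forms [21, Ch. VII, §4], it continues analytically to complex $|\tau|\le2c\sqrt{\Lambda_j}$ and moves by less than $\Lambda_j/8$. For real $\tau$ the continuation equals $e_j(x+\tau)$, by the first claim. Cauchy's estimate proves (B).

We now show inductively that $I_j=\{e_j\le E_j+\Lambda_j/8\}$ is an interval, possibly empty, on which
$$
e_j''\ge\frac2{M+1}-C\sum_{i\le j}\eta_i^{1/3}.
$$
The right side is at least $1/(M+1)$ for small $\eta$. Suppose the claim holds for $j$, and let
$$
I'=\{e_j\le E_j+(\tfrac1{16}+\eta_j)\Lambda_j\}\subset I_j .
$$
By convexity $I'$ is an interval, and by (A) it contains $I_{j+1}$. On $I'$ we have $e_{j+1}\le e_j\le E_{j+1}+\Lambda_{j+1}/4$. Hence (B) applies to both functions, and (A) holds within distance $c\sqrt{\Lambda_j}$ of $I'$. For $f=e_j-e_{j+1}$, Taylor's formula gives
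$$
|f''|\le4\eta_j\Lambda_j\tau^{-2}+C\tau\Lambda_j^{-1/2}\quad\text{on }I'
$$
for $0<\tau\le c\sqrt{\Lambda_j}$. With $\tau=\eta_j^{1/3}\sqrt{\Lambda_j}$ we get $|f''|\le C\eta_j^{1/3}$. So $e_{j+1}$ is convex on $I'$, and the claim holds for $j+1$.

For $j=0$ we compare $e_0$ with the parabola $e_*(x)=x^2/(M+Q)+Q\nu_*$. By (3), $|e_0-e_*|\le C\eta$ wherever one of them is below $E_0+\Lambda_0/2$. The same argument applies with $I'=\{e_*\le E_0+\Lambda_0/8+C\eta\}$.

Thus $e_J(x)\ge e_J(0)+cx^2$ on $I_J$, while $e_J\ge E+\Lambda/8$ elsewhere. This proves the remaining claims. ∎

We can now improve the exponent in (5). Note that $\frac3{220}>\kappa$.

**Lemma 8.** *If $\varepsilon\le c$, then $\|\Pi_\varepsilon T\Pi_\varepsilon\|\le C\eta\,\varepsilon^{1/2+3/220}$ for all models and all $T\in\mathcal T$.*

*Proof.* Set
$$
\lambda=2\varepsilon,\qquad\gamma=\lambda^{1/110},\qquad\Lambda=\lambda\gamma^{-10},\qquad r=\gamma^4 .
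$$
Then $\Lambda^\delta=\gamma$ and $\Lambda\le r^2$. The operators $K,V,S$ refer to the scale $\lambda$ unless indicated otherwise. Let $\Phi,\Phi'\in\operatorname{Ran}\Pi_\varepsilon$ be normalised, and let $k$ be the momentum in the definition of $T$. We must show that $|\langle\Phi',T\Phi\rangle|\le C\eta\sqrt\lambda\,\gamma^{3/2}$.

*Step 1: the dressed momentum is small.* For $\lambda\le\lambda'\le\lambda\gamma^{-6}$ let
$$
p_{\lambda'}=p+\int_{\varpi\ge\lambda'}q\,b_q^*b_q\,dq,\qquad\chi_{\lambda'}=\mathbf 1(|p_{\lambda'}|>r).
$$
The operator $p_{\lambda'}$ is the total momentum of the hard model at scale $\lambda'$. It commutes with the operator $K$ of any scale $\ge\lambda'$. Raise the dispersion of this hard model to $\Lambda'=\lambda'\gamma^{-2}\le\Lambda$. This does not lower its ground state energy, so (12) gives
$$
c\Lambda'\chi_{\lambda'}\le L_h+\Lambda'N[\lambda',\Lambda'],
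$$
with $L_h$ at scale $\lambda'$. By (8) and Lemma 6(a) we conclude that
$$
\|\chi_{\lambda'}\Pi_{\lambda'/2}\|\le C\gamma. \tag{13}
$$

Now let $t\in\{\lambda,\lambda\gamma^{-4}\}$ and $\lambda'=t\gamma^{-2}$. For any $\Psi$ we have $\|(1-\Pi_{\lambda'/2})\Psi\|\le C\gamma\|\Psi\|_t$. With (13) this gives $\|\chi_{\lambda'}\Psi\|\le C\gamma\|\Psi\|_t$. Using (8) at scale $\lambda'$ twice, we also have
$$
\langle\chi_{\lambda'}\Psi,L\chi_{\lambda'}\Psi\rangle\le4\langle\Psi,(L+\lambda')\Psi\rangle\le4\lambda'\|\Psi\|_t^2 .
$$
Together these bounds yield
$$
\|\chi_{t\gamma^{-2}}\Psi\|_{t\gamma^{-4}}\le C\gamma\|\Psi\|_t,\qquad t\in\{\lambda,\lambda\gamma^{-4}\}. \tag{14}
$$

*Step 2: the term of second order.* Let $G=(K+\Lambda)^{-1}$. We claim that
$$
|\langle\Phi',TGV\Phi\rangle|\le C\eta\sqrt\lambda\,\gamma^2. \tag{15}
$$
By (10), for a soft set $X$ of density $\rho$,
$$
\|GV(X)\Psi\|_\Lambda\le C\sqrt{\rho\lambda/\Lambda}\,\|S\Psi\|_\Lambda,\qquad\|GT\Psi\|_\Lambda\le C\eta\Lambda^{-1/2}\|\Psi\|_\Lambda. \tag{16}
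$$
Let $X_1$ be the set of soft modes within distance $2r$ of $k$ or $-k$, and let $X_2$ be the set of the other soft modes. The set $X_1$ has density $Cr^{d-1}\le C\gamma^4$. By (10), (16) and Lemma 6(b), its contribution satisfies (15).

For $X_2$ we first change the resolvent. Let $K_2,S_2$ refer to the scale $\lambda_2=\lambda\gamma^{-6}$, and put $G_2=(K_2+\Lambda)^{-1}$. The bounds (16) also hold for $G_2$. By (8),
$$
K-K_2=V(\{\lambda\le\varpi<\lambda_2\})+\text{const},\qquad|\text{const}|\le C\lambda_2 .
$$
We apply (10) at scale $\lambda_2$, with $S_2$ acting on the left vector. Since $S_2$ commutes with $G_2$ and $T^*$, Lemma 6(b) and (16) give
$$
\begin{aligned}
|\langle\Phi',T(G-G_2)V(X_2)\Phi\rangle|
&=|\langle G_2T^*\Phi',(K-K_2)GV(X_2)\Phi\rangle|\\
&\le C\sqrt{\lambda_2\Lambda}\,\|G_2T^*S_2\Phi'\|_\Lambda\,\|GV(X_2)\Phi\|_\Lambda\\
&\le C\eta\sqrt{\lambda\lambda_2/\Lambda}=C\eta\sqrt\lambda\,\gamma^2 .
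\end{aligned}
$$

It remains to treat $B=TG_2V(X_2)S^{-1}$. By (10) and (16),
$$
|\langle\Psi',B\Psi\rangle|\le C\eta\sqrt\lambda\,\|\Psi'\|_t\|\Psi\|_t\qquad\text{for }t=\lambda\gamma^{-8}\le\Lambda .
$$
For $\lambda\le\lambda'\le\lambda_2$, the operator $B$ changes $p_{\lambda'}$ by $-k\pm q$ with $q\in X_2$. This vector is longer than $2r$, so $(1-\chi_{\lambda'})B(1-\chi_{\lambda'})=0$. Therefore
$$
\langle\Psi',B\Psi\rangle=\langle\chi_{\lambda'}\Psi',B\Psi\rangle+\langle(1-\chi_{\lambda'})\Psi',B\chi_{\lambda'}\Psi\rangle .
$$
Take $\lambda'=\lambda\gamma^{-6}$ and use (14). The bound on $B$ then holds for $t=\lambda\gamma^{-4}$, with an extra factor $C\gamma$. Repeating this with $\lambda'=\lambda\gamma^{-2}$ gives
$$
|\langle\Psi',B\Psi\rangle|\le C\eta\sqrt\lambda\,\gamma^2\,\|\Psi'\|_\lambda\|\Psi\|_\lambda .
$$
The choice $\Psi'=\Phi'$, $\Psi=S\Phi$ and Lemma 6(b) complete the proof of (15).

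*Step 3: conclusion.* We have $K\Phi=\Theta-V\Phi$, where $\Theta=(L+E-E_h)\Phi$ has norm at most $C\lambda$. Hence
$$
\Phi=\Phi_0+\Phi_1,\qquad\Phi_0=\Lambda G\Phi,\qquad\Phi_1=G\Theta-GV\Phi .
$$
Here $\|G\Theta\|_\Lambda\le C\gamma^{10}$, and $\|\Phi_1\|_\Lambda\le C\gamma^5$ by (16). Decompose $\Phi'$ in the same way. Then
$$
\langle\Phi',T\Phi\rangle=\langle\Phi',T\Phi_1\rangle+\langle\Phi_1',T\Phi\rangle-\langle\Phi_1',T\Phi_1\rangle+\langle\Phi_0',T\Phi_0\rangle .
$$
Recall that $\sqrt\Lambda=\sqrt\lambda\,\gamma^{-5}$. By (10), and by (15) for $T$ and $T^*$, the first three terms are at most $C\eta\sqrt\lambda\,\gamma^2$.

For the last term let $D=K+\lambda$ and $\chi=\chi_\lambda$. These operators commute. Since $|k|>2r$, we have $(1-\chi)T(1-\chi)=0$. By (13), $\|\chi\Phi_0\|\le C\gamma$, and likewise for $\Phi_0'$. So (6), with $w_h\le D^s$, gives
$$
|\langle\Phi_0',T\Phi_0\rangle|\le C\eta\big(\gamma\|D^s\Phi_0\|+\gamma\|D^s\Phi_0'\|+\|D^s\chi\Phi_0\|+\|D^s\chi\Phi_0'\|\big).
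$$
The first two terms in the bracket are at most $C\sqrt\lambda\,\gamma^2$, because
$$
\|D^s\Phi_0\|\le C\Lambda^\delta\|D^{1/2}\Phi\|\le C\gamma\sqrt\lambda .
$$

We split $D^s\chi\Phi_0$ at $D=\Lambda_1:=\lambda/\gamma$. Note that $\Lambda_1^s\le\sqrt{\lambda\gamma}$. The part with $D\le\Lambda_1$ therefore has norm at most $C\gamma\Lambda_1^s\le C\sqrt\lambda\,\gamma^{3/2}$. For the other part, use $D\Phi=\lambda\Phi+\Theta-V\Phi$ together with (7) and Lemma 6(b). This gives, for all $\Psi'$,
$$
|\langle\Psi',D\Phi\rangle|\le C\big(\sqrt\lambda\,\|D^s\Psi'\|+\lambda\|\Psi'\|\big).
$$
Insert $\Psi'=\mathbf 1(D>\Lambda_1)D^{s-1}\Lambda G\,\xi$ with $\|\xi\|=1$. We obtain
$$
\|\mathbf 1(D>\Lambda_1)D^s\Phi_0\|\le C\big(\sqrt\lambda\,\Lambda^{2\delta}+\lambda\Lambda_1^{s-1}\big)\le C\sqrt\lambda\,\gamma^{3/2}.
$$
The same bounds hold for $\Phi_0'$, and the lemma follows. ∎

We now drop assumption (5) and return to the original model, without cutoff. Let $H^\Lambda$ be the model with $Y=\mathbb R^d$ and dispersion $\max\{\omega,\Lambda\}$, and let $E^\Lambda$ be its ground state energy.

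**Proposition 9.** *Suppose that the parameters are $\eta$-free for all $u\in(2,\infty]$, with $\eta$ small enough. Then $E$ is an eigenvalue of $H(P)$ if and only if $P=0$. The eigenspace is spanned by at most two unit vectors $\Psi_Q$, of distinct charges $Q\in\{0,1\}$. They satisfy*
$$
\|\Psi_Q-\Omega_Q\|\le C\eta,\qquad\langle\Psi_Q,N[0,\Lambda]\Psi_Q\rangle\le C\eta^2\Lambda^{2\delta}\quad(\Lambda\le\tfrac12),\qquad Q\nu_*\le E_*+C\eta. \tag{17}
$$

*Proof.* First let $u<\infty$. Choose $\varepsilon_1$ so small that Lemma 8 applies and its constant satisfies $C\varepsilon_1^{3/220-\kappa}\le\frac12$. This choice depends only on $d$ and $M$. By (4), assumption (5) holds for $\varepsilon=\varepsilon_1$ once $\eta$ is replaced by $C\eta/\varepsilon_1$, which is still small.

If (5) holds for some $\varepsilon\le\varepsilon_1$, then Lemma 8 gives, for $t\in[\varepsilon/2,\varepsilon]$,
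$$
\|\Pi_tT\Pi_t\|\le\|\Pi_\varepsilon T\Pi_\varepsilon\|\le\tfrac12\eta\varepsilon^{1/2+\kappa}\le\eta t^{1/2+\kappa}.
$$
So (5) holds for $\varepsilon/2$, and by induction for all $\varepsilon>0$. Lemmas 6(a) and 7 therefore hold at all scales. They carry over to $u=\infty$ by norm resolvent convergence and lower semicontinuity. The soft modes are coupled by a bounded operator, so also for $u=\infty$,
$$
H\le H^\Lambda\le H+\Lambda N[0,\Lambda],\qquad E\le E^\Lambda\le E+Cg\sqrt\Lambda .
$$

Let $\Psi$ be a normalised eigenvector of $H(P)$ with eigenvalue $E$. Lemma 6(a), with $t\to0$, gives the second bound in (17). It also shows that $\Psi$ lies within $C\eta$ of the span of $\Omega_0$ and $\Omega_1$. So only the charges $0$ and $1$ occur, each at most once, and the first bound holds for a suitable phase. Using $\Psi$ as a trial state in (12), we get
$$
c\min\{\Lambda,P^2\}\le C\Lambda^{1+2\delta}\qquad\text{for all small }\Lambda .
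$$
This forces $P=0$. The third bound in (17) follows by comparing $\langle\Psi_Q,R\Psi_Q\rangle=1+O(\eta)$ with $\langle\Omega_Q,R_*\Omega_Q\rangle=(Q\nu_*-E_*+1)^{-1}$.

For existence, Lemmas 6 and 7 show that $H^\Lambda(0)$ has a normalised ground state within $C\eta$ of $\Omega_0$ or $\Omega_1$. Its energy with respect to $H(0)$ is at most $E^\Lambda$, which tends to $E$ as $\Lambda\to0$. A weak limit point is non-zero. By lower semicontinuity it is an eigenvector of $H(0)$ with eigenvalue $E$. ∎

*Proof of Theorem 1.* By Lemma 4(a), Proposition 9 applies for every $\nu$, with $\eta=Cg$. Let $\mathcal I_Q$ be the set of $\nu$ for which $\Psi_Q$ exists. Then $\mathcal I_0\cup\mathcal I_1=\mathbb R$. By (17),
$$
\mathcal I_0\subset[-Cg,\infty),\qquad\mathcal I_1\subset(-\infty,Cg].
$$
Both sets are closed, by the weak limit argument just used.

Changing $\nu$ to $\nu'$ adds $(\nu'-\nu)n$ to $H$, so $E$ is concave. For $\nu\in\mathcal I_Q$ put $n_Q(\nu)=\langle\Psi_Q,n\Psi_Q\rangle$. Then
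$$
E(\nu')\le E(\nu)+(\nu'-\nu)\,n_Q(\nu)\quad\text{for all }\nu',\qquad|n_Q(\nu)-Q|\le Cg^2<\tfrac12. \tag{18}
$$
If $\nu\in\mathcal I_0$ and $\nu'\in\mathcal I_1$, adding the two versions of (18) gives $(\nu'-\nu)(n_0(\nu)-n_1(\nu'))\ge0$. Hence $\nu'\le\nu$. It follows that
$$
\mathcal I_1=(-\infty,\nu_c],\qquad\mathcal I_0=[\nu_c,\infty)
$$
for a single $\nu_c\in[-Cg,Cg]$. This proves (a). Part (b) follows because $\Psi_1\perp\Omega_0$.

By (18), part (c) follows once we know that $n_Q$ is continuous on $\mathcal I_Q$. Let $\nu,\nu'\in\mathcal I_Q$ be close, and consider $H^\Lambda_Q(0)$ at detuning $\nu$. By (17), both $\Psi_Q(\nu)$ and $\Psi_Q(\nu')$ have energy at most
$$
E^\Lambda+C\Lambda^{1+2\delta}+2|\nu-\nu'| .
$$
By Lemma 7, both therefore lie within $C(\Lambda^{2\delta}+|\nu-\nu'|/\Lambda)^{1/2}$ of the same one-dimensional subspace. The choice $\Lambda=|\nu-\nu'|^{1/2}$ gives continuity. ∎

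*Proof of Theorem 2.* By Lemma 4(b), Proposition 9 applies for large $|\nu|$, with $\eta\to0$ as $|\nu|\to\infty$. The last bound in (17) excludes $Q=1$ as $\nu\to+\infty$ and $Q=0$ as $\nu\to-\infty$. The first bound gives the statements on $Z$. ∎

Two questions remain open here. Theorem 2 does not give the order of the transition for large $g$, and the limit $g=\infty$ is not covered. In both cases the crossing takes place where (3) fails, so one would need non-perturbative information at the scale of the Fermi energy.

## A Appendix

In this appendix we remove the ultraviolet cutoff, prove Lemma 4, and identify $E(\nu)$ as a thermodynamic limit. The Schur complement used below is the two-channel analogue of the operator $\phi$ of [4, 5].

**Construction of $H$.** Fix a model, and omit the bounded term $V(\{|k|\le2\})$ from its Hamiltonian. Call the result $H'$. Put
$$
A=\frac{p^2}M+H_f,\qquad A'=\frac{p^2}{M+1}+H_f,\qquad\psi_u=\int_{2<|k|\le u}e^{iky}b_k\,dk .
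$$
For $z\le-1$ define
$$
\phi(z)=A'+\nu_u-z-g^2\psi_u(A-z)^{-1}\psi_u^* .
$$
If $\phi(z)$ is strictly positive, then $H'>z$. With respect to the decomposition into $n=0$ and $n=1$, we then have
$$
(H'-z)^{-1}=\big((A-z)^{-1}\oplus0\big)+J\phi(z)^{-1}J^*,\qquad J=\begin{pmatrix}-g(A-z)^{-1}\psi_u^*\\1\end{pmatrix}. \tag{19}
$$
Let
$$
\theta(z)=\int_{|k|>2}\frac{dk}{k^2(k^2+|z|)}.
$$
This is finite for $d\le3$, and it tends to $0$ as $z\to-\infty$. The Cauchy–Schwarz inequality with the weight $k^2(k^2+|z|)$ gives
$$
\|\psi_u(A-z)^{-1}\|\le C\theta(z)^{1/2}. \tag{20}
$$

Normal ordering splits $\psi_u(A-z)^{-1}\psi_u^*$ into an exchange term and a direct term. The expectation of the exchange term is bounded in modulus by
$$
C\iint_{|k|,|q|>2}\frac{\|b_k\Psi\|\,\|b_q\Psi\|}{k^2+q^2+|z|}\,dk\,dq\le C\theta(z)\langle\Psi,H_f\Psi\rangle .
$$
Here we used $(k^2+q^2+|z|)^2\ge(k^2+|z|)(q^2+|z|)$. The direct term is $\int_{2<|k|\le u}(a+A-\beta)^{-1}dk$, where
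$$
a=(1+\tfrac1M)k^2-1-z,\qquad\beta=2p\cdot k/M .
$$
We symmetrise under $k\to-k$. Since $a+A\pm\beta\ge c(a+A)$ and $\beta^2\le CaA$,
$$
\Big|\frac{a+A}{(a+A)^2-\beta^2}-\frac1a\Big|=\frac{|\beta^2-A(a+A)|}{a\big((a+A)^2-\beta^2\big)}\le\frac{CA}{a^2}.
$$
It follows that
$$
\phi(z)=A'+\nu-z+g^2\Sigma(z)+g^2\mathcal E,\qquad\pm\mathcal E\le C\theta(z)A', \tag{21}
$$
where
$$
\Sigma(z)=\int_{2<|k|\le u}\Big(\frac1{(1+\frac1M)k^2}-\frac1a\Big)dk,\qquad\Sigma(-1)=0,\qquad0\le-\Sigma'(z)\le C\theta(z).
$$

For sufficiently negative $z$, (21) gives $\phi(z)\ge\frac12A'+1$. Now apply the same estimates to differences between two cutoffs. They show that $J$ converges in norm as $u\to\infty$, and that $\phi(z)$ converges in the form norm of $A'+1$. Both errors are $O(u^{-1/2})$. So (19) converges in norm, and this holds in each fibre, uniformly in $P$.

The limit is a sum of two non-negative operators without a common kernel. It is therefore the resolvent of a self-adjoint operator. Adding $V(\{|k|\le2\})$ defines $H$ for $u=\infty$.

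*Proof of Lemma 4.* It suffices to verify (3) for $H'$. Indeed, the second condition then bounds $V(\{|k|\le2\})$ by $C\eta(H'-E_*+1)$ in the sense of forms. So adding this term only multiplies $\eta$ by a constant.

For $\nu\ge-1$ let $\nu_*=\nu$. For $\nu<-1$ let $\nu_*\le-1$ be the unique solution of $\nu-z+g^2\Sigma(z)=0$. Since $\Sigma(z)\le C|z|$, we have $\nu_*\to-\infty$ as $\nu\to-\infty$, uniformly in $u$. At $z=E_*-1$, (21) becomes
$$
\phi(z)=A'+\nu_*-z+g^2\mathcal E',\qquad\pm\mathcal E'\le C\theta(z)(A'+1),
$$
and $\nu_*-z\ge1$. If $g^2\theta(z)$ is small, (19) and (20) give $\|R-R_*\|\le Cg\theta(z)^{1/2}$. This proves (a), because $\|g\sigma\|\le g$. It also proves (b) for $\nu\to-\infty$, because then
$$
\|\sigma^*R^{1/2}\|^2=\|(1-n)R(1-n)\|\le|z|^{-1}+Cg^2\theta(z)\to0 .
$$

For $\nu\to+\infty$, fix $z_0\le-1$ with $Cg^2\theta(z_0)\le\frac12$. Then $\phi(z_0)\ge\nu$. By (19), the resolvent of $H'$ at $z_0$ tends in norm to $(A-z_0)^{-1}\oplus0$. So does the resolvent of $H_0+\nu n$. By the functional calculus the same holds at $z=-1$. Hence $\|R-R_*\|\to0$ and $\|\sigma R^{1/2}\|^2=\|nRn\|\to0$. ∎

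**The thermodynamic limit.** After the particle–hole transformation, $E_\ell(\nu)$ is the lowest energy in the sector $Q=0$ of the discrete version of $H$. In this version $\int dk$ is replaced by $(2\pi/\ell)^d\sum_k$, and $\{b_k,b_q^*\}=(\ell/2\pi)^d\delta_{kq}$.

**Lemma 10.** *For all $g$ and $\nu$, $E_\ell(\nu)\to E(\nu)$ as $\ell\to\infty$.*

*Proof.* The estimates (20) and (21) hold for sums as well, uniformly in large $\ell$. Also $E_\ell\le0$, as the trial state $\Omega_0$ shows. So the limit $u\to\infty$ of the energies is uniform in $\ell$, and we may fix $u<\infty$. Below, $C'$ denotes constants independent of $\ell$.

Remove the modes with $\omega<\lambda$, and the uncoupled modes with $|k|>u$. Let $F_\ell$ be the lowest energy of the remaining operator, taken over all charges and momenta. Let $F$ be its continuum analogue. The soft coupling has norm at most $Cg\sqrt\lambda$ for large $\ell$. An almost minimising state for $F_\ell$ has $|Q|\le C'$, since each excitation costs at least $\lambda$. This charge can be cancelled by soft excitations of total energy $o(1)$ as $\ell\to\infty$. Hence
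$$
|E_\ell-F_\ell|\le Cg\sqrt\lambda+o(1),\qquad|E-F|\le Cg\sqrt\lambda .
$$
It remains to show that $F_\ell\to F$ for fixed $\lambda$.

In an almost minimising state the total number $N$ of excitations has expectation at most $C'$. The interaction is bounded. So the restriction to $N\le N_0$ changes $F_\ell$ and $F$ by at most $C'N_0^{-1/2}$. After this restriction only a bounded set of total momenta matters.

Identify each lattice mode with the normalised characteristic function of its cell. The discrete fibre operator then extends to the continuum Fock space, with $k$ and $\omega(k)$ replaced by step functions. The additional modes are uncoupled, and they carry positive energy and lattice momenta. So they do not change the infimum over $P$.

The step functions converge uniformly on bounded sets, and the coupling functions converge in $L^2$. On $N\le N_0$, the difference from the continuum fibre operator therefore tends to zero in norm, uniformly for bounded $P$. Letting $\ell\to\infty$ and then $N_0\to\infty$ gives $F_\ell\to F$. ∎

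*Proof of Corollary 3.* The energies converge by Lemma 10. The variational principle gives $E_\ell(\nu')\le E_\ell(\nu)+(\nu'-\nu)n_\ell(\nu)$ for all $\nu'$. Every limit point of $n_\ell(\nu)$ thus satisfies the same inequality for $E$. For $\nu\ne\nu_c$ it must equal $E'(\nu)$, by Theorem 1(c). ∎

## References

1. C. Trefzger and Y. Castin, Phys. Rev. A **85**, 053612 (2012).
2. P. Massignan, *Polarons and dressed molecules near narrow Feshbach resonances*, EPL **98**, 10012 (2012).
3. R. Qi and H. Zhai, *Highly polarized Fermi gases across a narrow Feshbach resonance*, Phys. Rev. A **85**, 041603 (2012).
4. M. Griesemer and U. Linden, *Stability of the two-dimensional Fermi polaron*, arXiv:1709.02691.
5. M. Griesemer and U. Linden, *Spectral theory of the Fermi polaron*, arXiv:1805.07229.
6. N. Prokof'ev and B. Svistunov, Phys. Rev. B **77**, 020408 (2008).
7. M. Punk, P. T. Dumitrescu and W. Zwerger, *Polaron-to-molecule transition in a strongly imbalanced Fermi gas*, Phys. Rev. A **80**, 053605 (2009).
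8. G. M. Bruun and P. Massignan, *Decay of polarons and molecules in a strongly polarized Fermi gas*, Phys. Rev. Lett. **105**, 020403 (2010).
9. M. M. Parish and J. Levinsen, *Highly polarized Fermi gases in two dimensions*, Phys. Rev. A **87**, 033616 (2013).
10. D. M. Edwards, *A smooth polaron-molecule crossover in a Fermi system*, arXiv:1307.7937.
11. G. Ness et al., *Observation of a smooth polaron-molecule transition in a degenerate Fermi gas*, Phys. Rev. X **10**, 041019 (2020).
12. T. Moser and R. Seiringer, *Stability of a fermionic N+1 particle system with point interactions*, Commun. Math. Phys. **356**, 329 (2017).
13. Y. Goto, *Stability and thermodynamic limit of N+M fermion systems with point interactions*, arXiv:2612.22150.
14. T. Moser and R. Seiringer, *Energy contribution of a point-interacting impurity in a Fermi gas*, Ann. Henri Poincaré **20**, 1325 (2019).
15. D. Mitrouskas, *Weak coupling limit for the ground state energy of the 2D Fermi polaron*, arXiv:2012.09621.
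16. A. Rosch and T. Kopp, *Heavy particle in a d-dimensional fermionic bath: a strong coupling approach*, Phys. Rev. Lett. **75**, 1988 (1995).
17. X. Chen, E. Dizer, E. Ramos Rodríguez and R. Schmidt, *Mass-gap description of heavy impurities in Fermi gases*, arXiv:2507.15957.
18. J. Fröhlich, *Existence of dressed one electron states in a class of persistent models*, Fortschr. Phys. **22**, 159 (1974).
19. V. Bach, J. Fröhlich and I. M. Sigal, *Spectral analysis for systems of atoms and molecules coupled to the quantized radiation field*, Commun. Math. Phys. **207**, 249 (1999).
20. A. Pizzo, *One-particle (improper) states in Nelson's massless model*, Ann. Henri Poincaré **4**, 439 (2003).
21. T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer (1976).
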